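\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{situation}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Fano hypersurfaces with arbitrary birational homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

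\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a field $F$. The set of $R$-equivalence classes of $X(F)$ is the set of components of a space $\cR(X/F)$, whose homotopy type is a stable birational invariant. We show that every finite complex is a homotopy retract of this space for some rationally connected $X$. One can take a geometrically rational variety or a smooth quartic over the real Puiseux series, or a smooth complex sextic viewed over a function field. The same holds for spaces of points in $\A^1$-homotopy theory. The proof uses a subspace of the Berkovich analytification, which we show to be birationally invariant up to weak equivalence. We do not know whether every finite complex occurs as the whole space.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety over a field $F$. By a theorem of Kahn and Sujatha \cite{KS}, Manin's set $X(F)/R$ is the set of morphisms from $\Spec F$ to $X$ in the category obtained from smooth varieties by inverting the birational morphisms. Every localization of a category has mapping spaces \cite{DK}. Thus $X(F)/R$ is the set of components of a space $\cR(X/F)$. Its homotopy type is a stable birational invariant of $X$, and it is contractible if $X$ is retract rational.

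Suppose that $X$ is geometrically rationally connected. The classical linear invariants are then tightly constrained. The group $A_0(X)$ of zero-cycles of degree zero is torsion, and it is killed by $2$ if $X$ becomes rational over a quadratic extension. One can ask whether $\cR(X/F)$ obeys similar constraints. Are its fundamental groups abelian? Are its higher homotopy groups torsion? Do they vanish above some degree independent of $X$?

The answer to each question is negative, in the following strong form. Let $\Delta$ be any nonempty finite simplicial complex. We show that $|\Delta|$ is a homotopy retract of $\cR(X/F)$ for a pair $(X,F)$ of each of these types:
\begin{enumerate}
\item[(i)] $F$ is the field of real Puiseux series, and $X$ is a smooth projective model of a conic bundle, rational over $F(\sqrt{-1})$ (Theorem \ref{conic});
\item[(ii)] $F$ is the same field, and $X$ is a smooth quartic hypersurface (Theorem \ref{quartic});
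\item[(iii)] $F$ is the function field of a complex abelian variety, and $X$ is a smooth sextic hypersurface defined over $\Q$ (Theorem \ref{sextic}).
\end{enumerate}
The hypersurfaces are Fano. In each case $|\Delta|$ is also a retract of the space $\cM(X/F)$ of maps from $\Spec F$ to $X$ in the $\A^1$-homotopy theory of Morel and Voevodsky \cite{MV}. In particular, every finitely presented group is a retract of a fundamental group of such a space.

We obtain retracts only, and we do not compute $\cR(X/F)$ in any of these examples. The method says nothing about the spaces $\cR(X/\C)$ and $\cR(X/\R)$.

The closest earlier work known to us is the following.
\begin{enumerate}
\item The set of components has been studied extensively. Koll\'ar \cite{Kol} used specialization to construct smooth quartics with infinitely many $R$-equivalence classes over fields such as $\R(\!(t)\!)$. Fiammengo and L\"uders \cite{FL} gave rationally connected complex varieties that are universally $CH_0$-trivial but not universally $R$-trivial. The relation with $\A^1$-homotopy theory is due to Asok and Morel \cite{AM} and to Cisinski and Kahn \cite{CK}.
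\item Kahn and Sujatha \cite{KS2} constructed higher birational invariants of a linear kind, the derived functors of unramified cohomology. These have transfers. We know of no earlier rationally connected example in which a fundamental group of $\cR(X/F)$ is nonabelian, or in which a higher homotopy group contains an element of infinite order.
\item De Fernex, Koll\'ar and Xu \cite{dFKX} proved that dual complexes of degenerations of complex rationally connected varieties are contractible. Brown and Foster \cite{BF} proved the corresponding statement for Berkovich spaces over $\C(\!(t)\!)$. Over that field the whole analytification therefore detects nothing.
\item Following the work of Schreieder \cite{Sch}, very general hypersurfaces of every positive dimension were shown to be stably irrational by Hotchkiss \cite{Hot} in degree at least five, and by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree four. Irrationality of our sextics is thus not the point. What we measure is how complicated the obstruction can be.
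\end{enumerate}

Our method is to give $F$ a non-archimedean absolute value, and to keep only the part $X^\flat$ of the Berkovich space where the residue field lies in a purely transcendental extension of the residue field of $F$. In \S\ref{s:inv} we prove that the weak homotopy type of $X^\flat$ is a stable birational invariant of the smooth variety $X$. No properness and no resolution of singularities are needed. This gives a map $\cR(X/F)\to X^\flat$ and a retraction criterion (\S\ref{s:crit}). In \S\ref{s:real} and \S\ref{s:complex}, an anisotropic form confines $X^\flat$, or an open and closed part of it, to a thin tube around a union of linear spaces with the combinatorics of $\Delta$. As in \cite{Kol} and \cite{CTPS}, the part of the special fibre without points over the relevant fields can be disregarded. We also show that $|\Delta|$ is a retract of $X^\flat$ for a very general complex sextic of any large dimension (Theorem \ref{general}). The last section compares these invariants with zero-cycles.

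\subsection*{Notation and background}
A \emph{variety} is an integral separated scheme of finite type over a field. Spaces are considered up to weak homotopy equivalence, and \emph{retract} means retract in the homotopy category.

Let $\Sm_F$ be the category of smooth $F$-varieties, and $S_b$ the class of birational morphisms. We write $\cR(X/F)$ for the space of maps from $\Spec F$ to $X$ in the $\infty$-categorical (Dwyer--Kan) localization of $\Sm_F$ at $S_b$. If $X$ is defined over a subfield of $F$, the notation refers to $X_F$. The homotopy category of this localization is the ordinary localization $S_b^{-1}\Sm_F$. We use two results of Kahn and Sujatha.
\begin{enumerate}
\item[(KS1)] A dominant morphism of smooth varieties inducing a purely transcendental extension of function fields is invertible in $S_b^{-1}\Sm_F$ \cite[Theorem 1.7.2]{KS}.
\item[(KS2)] If $X$ is smooth and proper and $Y$ is smooth, the set of morphisms $Y\to X$ in $S_b^{-1}\Sm_F$ is $X(F(Y))/R$ \cite[Theorem 6.6.3]{KS}.
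\end{enumerate}
Localization preserves final objects \cite[\S 7.1]{Cis}. Hence $\cR(\Spec F/F)$ is contractible, and so is $\cR(\A^n/F)$ by (KS1).

A \emph{valued field} is a field $F$ with a nontrivial non-archimedean absolute value. We write $\widehat F$ for its completion and $\widetilde F$ for its residue field. For a separated $F$-scheme $X$ of finite type, $X^\an$ is the Berkovich space of $X_{\widehat F}$ \cite{Ber}, and $\cH(x)$ is the completed residue field at $x\in X^\an$. If $X_{\widehat F}=\Spec A$, then $X^\an$ is the set of multiplicative seminorms on $A$ extending the absolute value of $\widehat F$, with the topology of pointwise convergence.

Let $H$ be a valued field and $\rho>0$. The \emph{Gauss norm} of radius $\rho$ on $H(T_1,\dots,T_n)$ is given by $|\sum c_\nu T^\nu|=\max|c_\nu|\rho^{|\nu|}$. Its residue field is a finitely generated purely transcendental extension of $\widetilde H$. Indeed, by induction it suffices to treat $n=1$. If no positive power of $\rho$ lies in $|H^\times|$, the residue field is $\widetilde H$. Otherwise it is generated by the class of $T^a/c$, where $a\geq1$ is minimal with $\rho^a=|c|$ for some $c\in H$.

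\section{A birational invariance theorem for Berkovich spaces}\label{s:inv}

Let $F$ be a valued field. Call an extension of $\widetilde F$ \emph{subrational} if it embeds over $\widetilde F$ in some $\widetilde F(T_1,\dots,T_n)$. Put
\[
X^\flat=\{x\in X^\an:\ \widetilde{\cH(x)}\text{ is subrational over }\widetilde F\},
\]
with the induced topology. A morphism $f\colon X\to Y$ gives embeddings $\cH(f(x))\subset\cH(x)$. So $X\mapsto X^\flat$ is a functor. It sends $\Spec F$ to a point.

\begin{thm}\label{invariance}
Let $X$ be a smooth separated $F$-scheme of finite type, and let $U\subset X$ be a dense open subscheme. Then $U^\flat\to X^\flat$ is a weak homotopy equivalence.
\end{thm}

Base change to $\widehat F$ preserves the hypotheses. For the proof we may therefore assume that $F$ is complete and $X$ is connected.

\subsection{Moving a point to the generic point}
Replacing a point by a small polydisc around it is a standard device; see \cite[Chapter 6]{Ber} and the inflation homotopy of Hrushovski and Loeser \cite{HL}. We need to know that it preserves $X^\flat$, so we give the construction.

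\begin{lemma}\label{flow}
Let $V=\Spec A$ be connected and \'etale over $\A^n_F$, and let $C\subset V^\an$ be compact. There are $\varepsilon>0$ and a continuous map $h\colon C\times[0,\varepsilon]\to V^\an$ such that:
\begin{enumerate}
\item[(a)] $h(y,0)=y$;
\item[(b)] for $\rho>0$, the point $h(y,\rho)$ lies over the generic point of $V$;
\item[(c)] if $y\in V^\flat$, then $h(y,\rho)\in V^\flat$ for all $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=(z_1,\dots,z_n)$ be the \'etale coordinates. There is a unique homomorphism of $F$-algebras
\[
\tau\colon A\to A[\![T_1,\dots,T_n]\!],\qquad \tau(f)=\sum_\nu\partial_\nu(f)T^\nu,
\]
with $\partial_0=\mathrm{id}$ and $\tau(z_i)=z_i+T_i$.

We first bound its coefficients. Since $A$ is \'etale over $F[z]$, it has a presentation $F[z,w_1,\dots,w_s]/(P_1,\dots,P_s)$ in which the matrix $(\partial P_i/\partial w_j)$ is invertible over $A$. Put $W=\tau(w)-w$. Expand $P(z+T,w+W)=0$ and multiply by the inverse matrix. This gives
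\[
W=\Psi(T,W),
\]
where $\Psi$ is a vector of polynomials over $A$ whose monomials $T^\mu W^\lambda$ all satisfy $2|\mu|+|\lambda|\geq2$. Let $B\geq1$ bound the coefficients of $\Psi$ on $C$. We claim that $|\partial_\nu w_j|\leq B^{2|\nu|-1}$ on $C$ for $\nu\neq0$. The coefficient of $T^\nu$ on the right involves only coefficients of $W$ of smaller degree. By induction, the contribution of the monomial $T^\mu W^\lambda$ has absolute value at most
\[
B\cdot B^{2(|\nu|-|\mu|)-|\lambda|}\leq B^{2|\nu|-1}.
\]
This proves the claim.

Fix $0<\varepsilon<B^{-2}$. The elements $f\in A$ such that
\begin{equation}\label{conv}
\sup_{y\in C}|\partial_\nu f(y)|\,\varepsilon^{|\nu|}\longrightarrow0\qquad(|\nu|\to\infty)
\end{equation}
form a subalgebra. It contains the $z_i$ and the $w_j$, so it is $A$. Define $h(y,\rho)$ to be the seminorm
\[
f\longmapsto\max_\nu|\partial_\nu f(y)|\,\rho^{|\nu|}.
\]
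It is multiplicative, because Gauss norms are. It depends continuously on $(y,\rho)$ by \eqref{conv}, and (a) is clear.

The map $A\to\cH(y)[\![T]\!]$ induced by $\tau$ is the map to the completed local ring of $V_{\cH(y)}$ at the rational point defined by $y$. It is flat and $A$ is a domain, so it is injective. This proves (b).

For $\rho>0$, this map embeds $\cH(h(y,\rho))$ isometrically in the completion of $\cH(y)(T_1,\dots,T_n)$ for the Gauss norm of radius $\rho$. The residue field of that completion is purely transcendental over $\widetilde{\cH(y)}$. This proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{invariance}}
Let $D$ be a closed ball of any dimension, possibly a point, and let $f\colon(D,\partial D)\to(X^\flat,U^\flat)$ be continuous. It suffices to deform $f$, through maps of pairs, to a map with values in $U^\flat$.

By compactness, there are connected affine open subsets $V_1,\dots,V_N$ of $X$, each \'etale over an affine space, and a partition of unity $\chi_1,\dots,\chi_N$ on $D$ with $f(\operatorname{supp}\chi_j)\subset V_j^\an$. We construct maps $f_0=f,f_1,\dots,f_N$ from $D$ to $X^\flat$ with the following property:
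\[
(*)\qquad\text{for each }s\in D,\text{ either }f_j(s)=f(s)\text{ or }f_j(s)\text{ lies over the generic point of }X.
\]

Suppose that $f_{j-1}$ has been constructed. By $(*)$, the compact set $f_{j-1}(\operatorname{supp}\chi_j)$ lies in $V_j^\an$. Let $\varepsilon$ and $h$ be given by Lemma \ref{flow} for this set. For $\lambda\in[0,1]$, consider the map equal to
\[
h\bigl(f_{j-1}(s),\lambda\varepsilon\chi_j(s)\bigr)
\]
on $\operatorname{supp}\chi_j$, and to $f_{j-1}(s)$ where $\chi_j(s)=0$. The two formulas agree on the intersection of these closed sets. They define a homotopy in $X^\flat$ from $f_{j-1}$ to a map $f_j$. Every stage satisfies $(*)$, and so sends $\partial D$ into $U^\flat$.

A point lying over the generic point continues to do so at all later stages. For every $s$ some $\chi_j(s)$ is positive. Hence all of $f_N(D)$ lies over the generic point, and in particular in $U^\flat$. \qed

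\subsection{The comparison maps}

\begin{cor}\label{compare}
The weak homotopy type of $X^\flat$ is a stable birational invariant of the smooth $F$-variety $X$. It is trivial if $X$ is retract rational. There are maps
\[
\cR(X/F)\to X^\flat,\qquad \cM(X/F)\to X^\flat,
\]
which are natural transformations of functors from $\Sm_F$ to the $\infty$-category of spaces.
\end{cor}

\begin{proof}
A birational morphism restricts to an isomorphism of dense open subsets. By Theorem \ref{invariance}, the functor $(-)^\flat$ therefore factors through the localization at $S_b$. By (KS1) it inverts the projections $X\times\A^n\to X$. This gives the first assertion, and shows that $(\A^n)^\flat$ is weakly contractible. If $X$ is retract rational, a dense open subset of $X$ is a retract of an open subset of some $\A^n$, and the second assertion follows. Since $(\Spec F)^\flat$ is a point, the functor gives a natural map from $\cR(X/F)$ to $X^\flat$.

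For the other map, we check that $(-)^\flat$ sends elementary Nisnevich squares to homotopy pushouts. It preserves finite disjoint unions, so consider the square given by an open subset $U$ of a connected $X$ and an \'etale map $V\to X$. If $U$ is empty, then $V\to X$ is an isomorphism. Otherwise $U\subset X$ and $U\times_XV\subset V$ are both dense, and Theorem \ref{invariance} applies to both. In either case we get a homotopy pushout. Being also $\A^1$-invariant, the functor extends to motivic spaces by their universal property. We conclude as before.
\end{proof}

\section{A retraction criterion}\label{s:crit}

A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices is a face. Barycentric subdivisions are flag, so we lose no homotopy types in the following setting.

\begin{situation}\label{sit}
Let $\Delta$ be a flag complex with vertices $1,\dots,m$, where $m\geq1$. Let $\mathcal N$ be the set of pairs $\{i,j\}$ of distinct nonadjacent vertices. We view $|\Delta|$ in the standard simplex of $\R^m$. For a nonempty face $\sigma$, put
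\[
A_\sigma=\Bigl\{x\in\A^m_F:\ \sum_ix_i=1,\quad x_i=0\text{ for }i\notin\sigma\Bigr\}.
\]
These affine spaces form a diagram indexed by the poset of nonempty faces.
\end{situation}

Fix $0<\varepsilon<1$. Consider the vectors $\xi\in\R_{\geq0}^m$ such that
\begin{equation}\label{tube}
\max_i\xi_i\geq1,\qquad \xi_i\xi_j\leq\varepsilon^2\quad\text{for }\{i,j\}\in\mathcal N.
\end{equation}
For such $\xi$, the indices $i$ with $\xi_i>\varepsilon$ form a nonempty set of pairwise adjacent vertices, hence a face. So the formula
\begin{equation}\label{retr}
r_\varepsilon(\xi)_i=\frac{\max(\xi_i-\varepsilon,0)}{\sum_j\max(\xi_j-\varepsilon,0)}
\end{equation}
defines a continuous map to $|\Delta|$. It sends vectors supported on a face $\sigma$ into the closed simplex $|\sigma|$.

\begin{prop}\label{criterion}
In Situation \ref{sit}, let $X$ be a smooth variety over a valued field $F$. Suppose given:
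\begin{enumerate}
\item[(a)] an open and closed subset $\Omega\subset X^\flat$ and a continuous map $r\colon\Omega\to|\Delta|$;
\item[(b)] continuous maps $j_\sigma\colon A_\sigma^\flat\to\Omega$, compatible with inclusions of faces, such that $r(j_\sigma(A_\sigma^\flat))\subset|\sigma|$.
\end{enumerate}
Then $|\Delta|$ is a retract of $X^\flat$. If the $j_\sigma$ come from compatible $F$-morphisms $A_\sigma\to X$, then $|\Delta|$ is also a retract of $\cR(X/F)$ and of $\cM(X/F)$.
\end{prop}

\begin{proof}
Extend $r$ to $X^\flat$ by a constant. Let $\Phi$ be $(-)^\flat$ or, under the last hypothesis, one of $\cR(-/F)$ and $\cM(-/F)$. Corollary \ref{compare} gives maps
\[
\hocolim_\sigma\Phi(A_\sigma)\longrightarrow\Phi(X)\longrightarrow X^\flat\xrightarrow{\ r\ }|\Delta|.
\]
By naturality and (b), their composite is also the composite
\[
\hocolim_\sigma\Phi(A_\sigma)\longrightarrow\hocolim_\sigma|\sigma|\longrightarrow|\Delta|.
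\]
Here the first arrow comes from a map between diagrams of weakly contractible spaces, so it is an equivalence. The second is the usual equivalence for the closed simplices of a complex. Thus an equivalence with target $|\Delta|$ factors through $\Phi(X)$.
\end{proof}

\section{Varieties over the field of real Puiseux series}\label{s:real}

In this section $F=\bigcup_{n\geq1}\R(\!(t^{1/n})\!)$, with a $t$-adic absolute value. Its residue field is $\R$, whose subrational extensions are formally real. Hence, for every point $x$ of a space $X^\flat$,
\begin{equation}\label{squares}
\Bigl|\sum_ic_i^2\Bigr|=\max_i|c_i|^2\qquad\text{for all }c_i\in\cH(x).
\end{equation}
We keep Situation \ref{sit}.

\subsection{Geometrically rational conic bundles}
Let $Y\subset\A^{m+2}_F$, with coordinates $x_1,\dots,x_m,u,v$, be given by
\begin{equation}\label{Y}
\sum_ix_i=1,\qquad u^2+v^2+\sum_{\{i,j\}\in\mathcal N}x_i^2x_j^2=tu.
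\end{equation}
Over $F(\sqrt{-1})$, an affine change of $(u,v)$ turns the second equation into
\[
u'v'=t^2/4-\sum_{\{i,j\}\in\mathcal N}x_i^2x_j^2.
\]
The right side is not identically zero on the hyperplane $\sum x_i=1$. So $Y$ is geometrically integral, and it is rational over $F(\sqrt{-1})$.

\begin{thm}\label{conic}
Let $X$ be a smooth projective model of $Y$. Then $X$ is rational over $F(\sqrt{-1})$, and $|\Delta|$ is a retract of $\cR(X/F)$. If $X$ contains the smooth locus of $Y$ as an open subset, then $|\Delta|$ is also a retract of $\cM(X/F)$.
\end{thm}

\begin{proof}
Let $Y^\circ$ be the smooth locus. At a point of $(Y^\circ)^\flat$, equations \eqref{squares} and \eqref{Y} give
\[
\max\Bigl(|u|,\ |v|,\ \max_{\{i,j\}\in\mathcal N}|x_ix_j|\Bigr)^2=|t|\,|u|.
\]
It follows that $|u|\leq|t|$, and then that $|x_ix_j|\leq|t|$ for $\{i,j\}\in\mathcal N$. Also $\max|x_i|\geq1$, since $\sum x_i=1$. Thus $(|x_i|)_i$ satisfies \eqref{tube} with $\varepsilon=|t|^{1/2}$, and \eqref{retr} defines a map $r\colon(Y^\circ)^\flat\to|\Delta|$.

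Embed $A_\sigma$ in $Y$ by setting $u=v=0$. The derivative of the second equation with respect to $u$ equals $-t$ there, so the image lies in $Y^\circ$. Proposition \ref{criterion} applies to $Y^\circ$, and $\cR(X/F)\simeq\cR(Y^\circ/F)$.

If $Y^\circ\subset X$, then $(Y^\circ)^\flat\to X^\flat$ is a weak equivalence. The retraction $\cM(Y^\circ/F)\to(Y^\circ)^\flat\to|\Delta|$ therefore factors through $\cM(X/F)$.
\end{proof}

\subsection{Smooth quartic hypersurfaces}
We use the following observation twice.

\begin{lemma}\label{bertini}
Let $K$ be a field of characteristic zero and $c\in K^\times$. Let $f$ be a form of degree $d\geq2$ over $K$ in variables $x_1,\dots,x_M,u_1,\dots,u_N$, with $N\geq M$. Suppose that $f$ has no term of degree one in the $u_s$. Then there are forms $G_s$ of degree $d-1$ with integer coefficients such that the hypersurface $f+c\sum_su_sG_s=0$ is smooth.
\end{lemma}

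\begin{proof}
Let $\Pi\simeq\P^{M-1}$ be the subspace $u=0$. The linear system spanned by $f$ and the forms $u_sG$ has no base point outside $\Pi$. By Bertini's theorem, the hypersurface is smooth outside $\Pi$ for general $G_s$. Along $\Pi$, the derivative of the equation with respect to $u_s$ is $cG_s$. Since $N\geq M$, general forms $G_1,\dots,G_N$ have no common zero on $\Pi$. Finally, integer points are Zariski dense in the space of coefficients.
\end{proof}

\begin{thm}\label{quartic}
For every $n\geq\max(2m-2,3)$, there is a smooth quartic hypersurface $X\subset\P^{n+1}_F$ such that $|\Delta|$ is a retract of $\cR(X/F)$ and of $\cM(X/F)$.
\end{thm}

\begin{proof}
Put $N=n+2-m\geq m$. By Lemma \ref{bertini}, we can choose integral cubic forms $G_s$ such that
\[
X:\qquad\sum_{\{i,j\}\in\mathcal N}x_i^2x_j^2+\sum_{s=1}^Nu_s^4+t\sum_{s=1}^Nu_sG_s=0
\]
is smooth. At a point of $X^\flat$, scale the coordinates so that their largest absolute value is $1$. The absolute values of the coordinates are then continuous functions of the point. By \eqref{squares}, we have $|u_s|^4\leq|t|<1$ for all $s$, and $|x_ix_j|^2\leq|t|$ for $\{i,j\}\in\mathcal N$. Hence $\max|x_i|=1$, and \eqref{tube} holds with $\varepsilon=|t|^{1/4}$. Apply Proposition \ref{criterion} with $\Omega=X^\flat$ and the morphisms $A_\sigma\to X$, $x\mapsto(x:0)$.
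\end{proof}

\section{Complex sextic hypersurfaces}\label{s:complex}

Over $\C$ no anisotropic form of large rank is available. We replace its coefficients by coordinate functions on a product of elliptic curves. These coefficients cannot vary inside $X^\flat$, because an abelian variety contains no rational curve. For the use of diagonal forms with monomial coefficients in degenerations of hypersurfaces, see \cite{Sch}.

\subsection{The singular model}
We keep Situation \ref{sit}. Fix integers
\[
e\geq22m^3+1,\qquad1\leq N\leq m(3e+1).
\]
Extend the $5$-adic absolute value of $\Q$ to $\C$, and let $k$ be the residue field. The elliptic curve $E$ given by $y^2=a^3+1$ has good reduction at $5$. Let $F=\C(E^e)$, with coordinates $(a_l,y_l)$ on the $l$-th factor. The Gauss norm of radius $1$ on $\C(a_1,\dots,a_e)$ extends to $F$, with residue field
\[
L=\widetilde F=k(E^e).
\]
A bar denotes a residue class.

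\begin{lemma}\label{residue}
Let $L'/L$ be subrational.
\begin{enumerate}
\item[(a)] $E(L')=E(L)$.
\item[(b)] The forms $\sum_{l<l'}\bar a_l\bar a_{l'}Z_{ll'}^2$ and $\sum_l\bar a_lZ_l^5$ have no nontrivial zero over $L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $L'=L(T_1,\dots,T_n)$. Part (a) holds because rational maps from affine space to $E$ are constant.

For (b), embed $L'$ in $k(T_1,\dots,T_n)(\!(\bar a_1)\!)\cdots(\!(\bar a_e)\!)$ by expanding $\bar y_l=\sqrt{1+\bar a_l^3}$. This field has a valuation with group $\Z^e$, of which the values of the $\bar a_l$ form a basis. The nonzero terms of the first sum have distinct values modulo $2\Z^e$. Those of the second have distinct values modulo $5\Z^e$. So no cancellation can occur.
\end{proof}

Put $b_l=a_l^2$, and let
\[
W=\{1\}\cup\{a_l,b_l,y_l:1\leq l\leq e\}\subset F.
\]
Every element of $W$ has absolute value $1$. Take the projective space with coordinates $x_{i,w}$, for $1\leq i\leq m$ and $w\in W$, and $u_1,\dots,u_N$. Here $w$ is only a label. Write $x_i=x_{i,1}$. Let $\mathcal G$ be the following list of quadratic forms with integer coefficients:
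\begin{align}
&x_ix_{j,w}-x_jx_{i,w}&&(i\neq j,\ w\in W),\label{g1}\\
&x_ix_{i,b_l}-x_{i,a_l}^2,\qquad x_{i,y_l}^2-x_{i,a_l}x_{i,b_l}-x_i^2&&(1\leq i\leq m,\ 1\leq l\leq e),\label{g2}\\
&x_iu_s&&(1\leq i\leq m,\ 1\leq s\leq N),\label{g3}\\
&x_ix_j&&(\{i,j\}\in\mathcal N).\label{g4}
\end{align}
The list has at most $11m^2e$ members, and $11m^3e\leq e(e-1)/2$. So we can choose an injection
\[
(i,g)\longmapsto\{l(i,g),\,l'(i,g)\}
\]
from $\{1,\dots,m\}\times\mathcal G$ to the set of two-element subsets of $\{1,\dots,e\}$. Define the sextic form
\[
f=\sum_{i=1}^m\sum_{g\in\mathcal G}x_{i,a_{l(i,g)}}\,x_{i,a_{l'(i,g)}}\,g^2.
\]

As before, we scale the coordinates of a Berkovich point so that their largest absolute value is $1$.

\begin{lemma}\label{clopen}
Let $P$ be a complex sextic form whose coefficients have absolute value at most $|5|$. Let $X$ be the hypersurface $f+P=0$ over $F$, and put
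\[
\Omega=\{x\in X^\flat:\ |u_s|<1\text{ and }|x_{i,w}-w\,x_i|<1\text{ for all }s,i,w\}.
\]
Then $\Omega$ is open and closed in $X^\flat$. At every point of $\Omega$,
\begin{equation}\label{bounds}
\max_i|x_i|=1,\qquad\max_{g\in\mathcal G}|g|\leq|5|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\Omega$ is open by definition. Let $x\in\Omega$. If all $|x_i|$ were smaller than $1$, the same would hold for all the coordinates. Thus $\max|x_i|=1$.

Suppose that some $g\in\mathcal G$ is nonzero at $x$, and choose $g_0\in\mathcal G$ with $|g_0|$ maximal. The residue class of $f/g_0^2$ is
\[
\sum_{i,g}\bar a_{l(i,g)}\,\bar a_{l'(i,g)}\,\bigl(\bar x_i\cdot\overline{g/g_0}\bigr)^2.
\]
The term with $g=g_0$ and $|x_i|=1$ is nonzero. By Lemma \ref{residue}(b), the sum is nonzero. Hence $|g_0|^2=|f|=|P|\leq|5|$, which proves \eqref{bounds}.

Now let $x\in X^\flat$ lie in the closure of $\Omega$. The conditions \eqref{bounds} are closed, so they hold at $x$. In particular every $g\in\mathcal G$ has residue class zero. Choose $i$ with $|x_i|=1$, and put $\xi_w=\bar x_{i,w}/\bar x_i$. The forms \eqref{g1} and \eqref{g3} give
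\[
\bar x_{j,w}=\xi_w\bar x_j,\qquad\bar u_s=0\qquad\text{for all }j,w,s.
\]
The forms \eqref{g2} give $\xi_{b_l}=\xi_{a_l}^2$ and $\xi_{y_l}^2=\xi_{a_l}^3+1$. By Lemma \ref{residue}(a), all the $\xi_w$ belong to $L$. Lift them to elements $w'\in F$. Then $x$ belongs to the open set defined by $|x_{j,w}-w'x_j|<1$ for all $j,w$. This set must meet $\Omega$. At a common point some $|x_j|$ equals $1$, so $|w-w'|<1$ for every $w$. Therefore $x\in\Omega$.
\end{proof}

By \eqref{g4} and \eqref{bounds}, the vector $(|x_i|)_i$ satisfies \eqref{tube} on $\Omega$, with $\varepsilon=|5|^{1/4}$. Let
\[
r\colon\Omega\to|\Delta|
\]
be the map given by \eqref{retr}. Define morphisms $\iota_\sigma$ from $A_\sigma$ to the ambient projective space over $F$ by
\[
x_{i,w}=w\,x_i,\qquad u_s=0.
\]
They are compatible with inclusions of faces, and every $g\in\mathcal G$ vanishes on their images.

\subsection{Smooth sextics with rational coefficients}

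\begin{thm}\label{sextic}
There is a smooth Fano sextic hypersurface $X$ over $\Q$ such that $|\Delta|$ is a retract of $\cR(X/F)$ and of $\cM(X/F)$, where $F=\C(E^e)$.
\end{thm}

\begin{proof}
Take $N=m(3e+1)$. The variables $u_s$ occur in $f$ only through their squares. By Lemma \ref{bertini}, there are integral quintic forms $G_s$ such that
\[
X:\qquad f+5\sum_su_sG_s=0
\]
is smooth. It lies in $\P^{2N-1}$ with $2N>6$, so it is Fano. The morphism $\iota_\sigma$ takes values in $X_F$. It maps $A_\sigma^\flat$ into $\Omega$, and $r$ maps the image into $|\sigma|$. Apply Lemma \ref{clopen} and Proposition \ref{criterion}.
\end{proof}

\subsection{Very general sextics}
After a small perturbation of the equation, the hypersurface need no longer contain the linear spaces above. Their Berkovich points can still be deformed.

\begin{thm}\label{general}
For every sufficiently large $n$, the following holds. Let $X\subset\P^{n+1}_\C$ be a sextic whose coefficients are algebraically independent over $\Q$. There is a finitely generated extension $F/\C$, with a non-archimedean absolute value, such that $|\Delta|$ is a retract of $(X_F)^\flat$.
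\end{thm}

\begin{proof}
Write $n+2=m(3e+1)+N$ with $e\geq22m^3+1$ and $1\leq N\leq3m$. Any two sextics as in the statement are conjugate under an automorphism of $\C$. So it suffices to treat one of them. Put $G=\sum_{i=1}^mx_{i,a_i}x_i^4$. Choose a sextic form $\Psi$ with algebraically independent coefficients of absolute value at most $|5|^3$, and take
\[
X:\qquad f+5u_1G+\Psi=0.
\]
Lemma \ref{clopen} applies to $X$.

Let $x\in A_\sigma^\flat$, and scale the coordinates of $\iota_\sigma(x)$ as usual. At this point $G=\sum a_ix_i^5$, so $|G|=1$ by Lemma \ref{residue}(b). Keep all coordinates fixed except $u_1=u$. Then $f=cu^2$, where $c$ is a quartic form in the $x_i$ and $|c|\leq1$. The equation of $X$ becomes
\[
u=-\frac{cu^2+\Psi(x,u)}{5G}.
\]
The right side maps the disc $|u|\leq|5|^2$ of $\cH(x)$ to itself, and multiplies distances by at most $|5|$. It has a unique fixed point in this disc. We obtain an $\cH(x)$-point of $X$, hence a point $j_\sigma(x)\in\Omega$. The $|x_i|$ are unchanged, so $r(j_\sigma(x))\in|\sigma|$. By uniqueness, the maps $j_\sigma$ are compatible with inclusions of faces.

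It remains to check continuity. Starting from $u=0$, the iterates are homogeneous rational functions of the $x_i$ of degree one, with powers of $G$ as denominators. They converge uniformly on $A_\sigma^\flat$. Thus the absolute value at $j_\sigma(x)$ of any form is a uniform limit of continuous functions of $x$. So $j_\sigma$ is continuous, and Proposition \ref{criterion} applies.
\end{proof}

\section{Comparison with zero-cycles and $R$-equivalence}

\begin{prop}\label{final}
Let $X/F$ be as in Theorem \ref{conic}.
\begin{enumerate}
\item[(a)] For every field $K$ containing $F$, the group $A_0(X_K)$ is killed by $2$.
\item[(b)] The space $\cR(X/F(\sqrt{-1}))$ is contractible.
\item[(c)] If $|\Delta|$ is not contractible, the generic point of $X$ is not $R$-equivalent over $F(X)$ to an $F$-point, and $X$ is not retract rational.
\end{enumerate}
\end{prop}

\begin{proof}
The variety $X$ is rational over $K(\sqrt{-1})$, so $A_0$ vanishes over that field. Restriction followed by the norm gives (a). Part (b) follows from (KS1).

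If the generic point is $R$-equivalent to an $F$-point, then by (KS2) the identity of $X$ factors through $\Spec F$ in $S_b^{-1}\Sm_F$. The same factorization exists, by (KS1), if $X$ is retract rational. In either case $\cR(X/F)$ is contractible, and so is its retract $|\Delta|$.
\end{proof}

\begin{cor}
In each of the classes {\rm(i)}, {\rm(ii)} and {\rm(iii)} of the introduction, the following hold for suitable base points.
\begin{enumerate}
\item[(a)] Every finitely presented group is a retract of $\pi_1\cR(X/F)$ for some pair $(X,F)$.
\item[(b)] For $q\geq2$, every finitely generated abelian group is a direct summand of $\pi_q\cR(X/F)$ for some pair $(X,F)$.
\end{enumerate}
\end{cor}

\begin{proof}
Take for $\Delta$ a flag triangulation of a presentation complex in (a), and of a finite Moore complex in (b).
\end{proof}

\begin{rmk}
Parts (a) and (b) of Proposition \ref{final} show that the positive homotopy groups of $\cR$ cannot carry norm maps with the usual degree formula. Such maps would force them to be killed by $2$ in the examples of Theorem \ref{conic}. For the same reason, $\cR(X/F)$ is in general not the space of homotopy fixed points of the Galois group acting on $\cR(X/F(\sqrt{-1}))$.
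\end{rmk}

\end{document}
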